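# The Chern–Simons–Schrödinger system is well-posed in $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chern–Simons–Schrödinger system in the Coulomb gauge is locally well-posed for arbitrary data in the scaling-critical space $L^2(\mathbb R^2)$, and that small data give global solutions which scatter. No symmetry is assumed. A gauge transformation turns the derivative nonlinearity into an operator-valued form of the one-dimensional null form $\partial_x(u\bar v)$, which is controlled by a bilinear Strichartz estimate. As a by-product, the KP-I equation is globally well-posed for small data in its critical space $\dot H^{-1/2,0}(\mathbb R^2)$.

## 1. Introduction

Write $(x_1,x_2)=(x,y)$, $D_\mu=\partial_\mu+iA_\mu$ and $j_k=\operatorname{Im}(\bar\phi D_k\phi)$, and fix $\kappa\in\mathbb R$. The Chern–Simons–Schrödinger system of Jackiw and Pi is
$$
\begin{gathered}
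iD_t\phi+D_1^2\phi+D_2^2\phi=\kappa|\phi|^2\phi,\qquad \partial_1A_2-\partial_2A_1=-\tfrac12|\phi|^2,\\
\partial_tA_1-\partial_1A_0=-j_2,\qquad \partial_tA_2-\partial_2A_0=j_1 .
\end{gathered}\tag{1.1}
$$
We impose the Coulomb gauge. With $r^2=x^2+y^2$, this means
$$
A_1=\frac{y}{4\pi r^2}*|\phi|^2,\qquad A_2=-\frac{x}{4\pi r^2}*|\phi|^2,\qquad A_0=\frac{x}{2\pi r^2}*j_2-\frac{y}{2\pi r^2}*j_1. \tag{1.2}
$$
The $L^2$ norm is conserved, and it is invariant under the scaling $\phi\mapsto\lambda\phi(\lambda^2t,\lambda x,\lambda y)$.

### Previous results

- Bergé, de Bouard and Saut [1] proved local well-posedness in $H^2$, and Huh [7] proved uniqueness in $H^1$.
- Lim [10] proved large-data local well-posedness in $H^s$ for $s\ge1$.
- Liu, Smith and Tataru [12] proved local well-posedness for *small* data in $H^s$, $s>0$, in the heat gauge.
- Oh and Pusateri [15] proved scattering for data that are small in weighted Sobolev spaces.
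- Liu and Smith [11] developed the $L^2$ theory under *equivariant symmetry*.

Liu and Smith state that "it is an open problem to determine whether the Chern-Simons-Schrödinger system is well-posed at the critical regularity in any gauge given small but otherwise arbitrary $L^2$ initial data." We solve this problem, and locally in time we also remove the smallness assumption.

### New results

A *smooth solution* is one in $C(I;H^\infty)$. Let $P_{>N}$ be the sharp Fourier cutoff to frequencies of size greater than $N$. Put $Y(I)=C_b(I;L^2)\cap L^4(I\times\mathbb R^2)$.

**Theorem 1.** *Let $\kappa\in\mathbb R$.*

**(a) Large data.** *For every $R>0$ there are $\varepsilon,T,C>0$ with the following property. Let $N>0$, and set*
$$\mathcal U=\{\phi_0\in L^2:\ \|\phi_0\|_2\le R,\ \|P_{>N}\phi_0\|_2\le\varepsilon\},\qquad I=[-TN^{-2},TN^{-2}].$$
*Data in $\mathcal U\cap H^\infty$ have smooth solutions of (1.1)–(1.2) on $I$. The solution map extends uniquely to a map $\mathcal U\to Y(I)$ satisfying*
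$$\|\phi-\psi\|_{Y(I)}\le C\|\phi_0-\psi_0\|_2. \tag{1.3}$$

**(b) Small data.** *There is $\varepsilon_0>0$ such that the same conclusions hold with $\mathcal U=\{\|\phi_0\|_2\le\varepsilon_0\}$ and $I=\mathbb R$. For each such solution there are $\phi_\pm\in L^2$ with $\|\phi(t)-e^{it\Delta}\phi_\pm\|_2\to0$ as $t\to\pm\infty$.*

**(c) Regularity.** *In both cases, $\sup_I\|\phi(t)\|_{\dot H^s}\le C\|\phi_0\|_{\dot H^s}$ for $0<s\le1$. For $0<s<1$ the solution map is continuous from $\mathcal U\cap H^s$ to $C_b(I;H^s)$.*

Every $L^2$ function is an interior point of one of the sets in (a). Every bounded subset of $H^s$, $s>0$, lies in one of them. So we also obtain large-data well-posedness in $H^s$ for $0<s<1$, with a lifespan depending only on the norm.

Rough solutions are understood as the unique limits of smooth ones. After the gauge transformation below, they satisfy the equation in the sense of distributions (Remark 6.1).

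Our main linear estimate has a second consequence, for the KP-I equation
$$q_t+q_{xxx}-6qq_x-3\partial_x^{-1}q_{yy}=0. \tag{1.4}$$
Its critical space $\dot H^{-1/2,0}$ has norm $\||\partial_x|^{-1/2}q\|_{L^2(\mathbb R^2)}$. Small-data well-posedness in this space is known for KP-II [5]. KP-I is known to be well-posed globally in the energy space [8] and locally in $H^{s,0}$ for $s>\frac12$ [4, 9]. Its flow is not $C^2$ in the inhomogeneous Sobolev spaces [14].

Let $E^\infty$ be the space of real $q$ with $q,\ \partial_x^{-1}q_y\in L^2_yH^k_x$ for all $k$.

**Theorem 2.** *There is $\delta>0$ such that the KP-I flow extends uniquely from $E^\infty$ data to all real data with $\|q_0\|_{\dot H^{-1/2,0}}<\delta$, as a map into $C_b(\mathbb R;\dot H^{-1/2,0})$ with Lipschitz constant $3$. Moreover,*
$$q(t)=\Psi^{-1}\big(e^{t\mathcal L}\Psi(q_0)\big),\qquad \mathcal L=-\partial_x^3+3\partial_x^{-1}\partial_y^2,$$
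*where $\Psi$ is biholomorphic near $0$ in the complexification of $\dot H^{-1/2,0}$.*

### Method

Chapouto, Forlano and Laurens [2] treat the one-dimensional intermediate NLS, whose nonlinearity is $u\,M\partial_x(|u|^2)$ for a Fourier multiplier $M$. They combine a gauge transformation with the estimate of Ozawa and Tsutsumi [16],
$$\big\||\partial_x|^{1/2}\big(e^{it\partial_x^2}f\ \overline{e^{it\partial_x^2}g}\big)\big\|_{L^2_{t,x}}\lesssim\|f\|_2\|g\|_2. \tag{1.5}$$
We carry this idea to two dimensions in three steps.

1. In a suitable gauge, (1.1) has the same structure for an $L^2_y$-valued function of $x$. The density $|u|^2$ is replaced by the kernel $u(x,y)\bar u(x,y')$, and $M$ by multiplication by $\operatorname{sgn}(y-y')$ (§2).
2. We make (1.5) stable under potentials in $L^2_t\dot H_x^{-1/2}$. Hadama [6] did this for scalar potentials, by bounding the Dyson series in operator norm, and deduced a small-data $L^2$ theory for the intermediate NLS. We follow his scheme, but we need operator-valued potentials. A convexity argument handles them and gives a stronger, Hilbert–Schmidt bound (§§3–4).
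3. For large data the resulting iteration is not contractive. We invert its linear part by a positive commutator argument (§5).

Apart from the free Strichartz estimates and basic pseudodifferential calculus, we use two published results.

- **[10, Theorem 1.1].** Data in $H^\infty$ have a unique local smooth solution of (1.1)–(1.2). It continues as long as its $H^1$ norm stays bounded.
- **[8, Theorem 1.1(a)].** Data in $E^\infty$ have a unique solution of (1.4) in $C(\mathbb R;E^\infty)$. This is used only for Theorem 2.

Inner products are conjugate-linear in the first slot. The Hilbert–Schmidt class is denoted by $\mathfrak S$. Constants may depend on $\kappa$.

## 2. The gauge transformation

Let $\theta=\arctan(y/x)\in[-\frac\pi2,\frac\pi2]$, a phase familiar from the theory of anyons (see for example [17]). Define
$$\chi[\phi]=-\tfrac1{4\pi}\,\theta*|\phi|^2,\qquad \mathcal G\phi=e^{i\chi[\phi]}\phi .$$
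Then $\mathcal G^{-1}u=e^{-i\chi[u]}u$, and
$$\|\chi[\phi]-\chi[\psi]\|_\infty\le\tfrac18(\|\phi\|_2+\|\psi\|_2)\|\phi-\psi\|_2 .$$
Hence $\mathcal G$ and $\mathcal G^{-1}$ are Lipschitz on bounded subsets of $L^2$ and of $Y(I)$. Derivatives of $\chi$ can be placed on $|\phi|^2$, so $\mathcal G$ also maps bounded subsets of $H^\infty$ to bounded subsets of $H^\infty$.

Put $\partial_y^{-1}g=\frac12\int\operatorname{sgn}(y-y')g(x,y')\,dy'$. For each $x$, let $u\otimes\bar v$ and $\mathcal Q(u,v)$ be the operators on $L^2_y$ with respective kernels
$$u(x,y)\bar v(x,y')\qquad\text{and}\qquad-\tfrac i2\operatorname{sgn}(y-y')\,\partial_x\big[u(x,y)\bar v(x,y')\big].$$
Thus
$$\mathcal Q(u,v)g=-iu_x\,\partial_y^{-1}(\bar vg)-iu\,\partial_y^{-1}(\bar v_xg). \tag{2.1}$$

**Lemma 2.1.** *If $\phi$ is a smooth solution of (1.1)–(1.2), then $u=\mathcal G\phi$ is a smooth solution of*
$$iu_t+\Delta u=\mathcal Q(u,u)u+\mathcal N(u),\qquad \mathcal N(u)=\tfrac1{16}\|u\|_{L^2_y}^4u+\kappa|u|^2u. \tag{2.2}$$

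*Proof.* The function $u$ solves (1.1) with potentials $B_\mu=A_\mu-\partial_\mu\chi$. In distributions,
$$\partial_y\theta=x/r^2,\qquad \partial_x\theta=-y/r^2+\pi\operatorname{sgn}(y)\delta(x).$$
Using (1.2) and $\partial_t|\phi|^2=-2(\partial_xj_1+\partial_yj_2)$, we find
$$B_2=0,\qquad B_1=a:=\tfrac12\partial_y^{-1}|u|^2,\qquad B_0=-\partial_y^{-1}j_1,$$
where $j_1=\operatorname{Im}(\bar uu_x)+a|u|^2$. Therefore
$$iu_t+\Delta u=-2iau_x-ia_xu-u\,\partial_y^{-1}\operatorname{Im}(\bar uu_x)+\big(a^2-\partial_y^{-1}(a|u|^2)\big)u+\kappa|u|^2u .$$
Since $a_x=\partial_y^{-1}\operatorname{Re}(\bar uu_x)$, the first three terms add up to $\mathcal Q(u,u)u$ by (2.1). Finally, $a|u|^2=\partial_y(a^2)$, and $a\to\pm\frac14\|u\|^2_{L^2_y}$ as $y\to\pm\infty$. So $a^2-\partial_y^{-1}(a|u|^2)=\frac1{16}\|u\|_{L^2_y}^4$. ∎

## 3. A Hilbert–Schmidt bound for the Dyson series

Let $\mathfrak h$ be a separable Hilbert space with a strongly continuous unitary group $U_\perp(t)$. On $\mathcal H=L^2(\mathbb R_x;\mathfrak h)$ put $U(t)=e^{it\partial_x^2}\otimes U_\perp(t)$. The constants in this section do not depend on $\mathfrak h$ or $U_\perp$.

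A hat denotes the unitary Fourier transform in $x$. For $\mathfrak S(\mathfrak h)$-valued functions of $(t,x)\in I\times\mathbb R$, set
$$\|V\|_{\mathcal V(I)}^2=\int_I\!\int|k|^{-1}\|\hat V(t,k)\|_{\mathfrak S}^2\,dk\,dt,\qquad \|\Gamma\|_{\mathcal B(I)}^2=\int_I\!\int|k|\,\|\hat\Gamma(t,k)\|_{\mathfrak S}^2\,dk\,dt .$$
Call $V$ *admissible* if $\|V\|_{\mathcal V}<\infty$ and $\hat V\in L^1(I\times\mathbb R;\mathfrak S)$. It need not be self-adjoint.

For admissible $V$, the operator norm of $W(t)=U(-t)V(t)U(t)$ is integrable. So we may define the strong integrals
$$W_n(I)=\int_{t_1>\dots>t_n,\ t_i\in I}W(t_1)\cdots W(t_n)\,dt_1\cdots dt_n .$$

**Proposition 3.1.** *We have $\|W_1(I)\|_{\mathfrak S}=2^{-1/2}\|V\|_{\mathcal V(I)}$. There is an absolute constant $C$ such that, for all $n\geq1$,*
$$\|W_n(I)\|_{\mathfrak S(\mathcal H)}\le\big(C\|V\|_{\mathcal V(I)}\big)^n .$$

*Proof.* **First order.** This is a dual form of (1.5). Let $p=-i\partial_x$, and for $\zeta=(k,l)$ let $\pi(\zeta)=e^{i(kx+lp)}$. Define
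$$\operatorname{Op}(F)=(2\pi)^{-1/2}\int\pi(\zeta)\otimes F(\zeta)\,d\zeta .$$
Its kernel is $(2\pi)^{-1/2}\int e^{ik(x+x')/2}F(k,x'-x)\,dk$. By Plancherel, $\operatorname{Op}$ extends to a unitary map from $L^2(\mathbb R^2;\mathfrak S(\mathfrak h))$ onto $\mathfrak S(\mathcal H)$.

Since $e^{-it\partial_x^2}e^{ikx}e^{it\partial_x^2}=\pi(k,2tk)$, we have $W_1(I)=\operatorname{Op}(F)$, where
$$F(k,2tk)=\frac{1_I(t)}{2|k|}\,U_\perp(-t)\hat V(t,k)U_\perp(t).$$
Here $F\in L^1$ and $\|F\|_2^2=\frac12\|V\|_{\mathcal V}^2$. This proves the first claim. The time attached to the point $\zeta=(k,l)$ is $t(\zeta)=l/(2k)$.

**Second order.** We have $\pi(\zeta_1)\pi(\zeta_2)=e^{i\sigma(\zeta_1,\zeta_2)}\pi(\zeta_1+\zeta_2)$ with $\sigma$ real. Write $\zeta_3=-\zeta_1-\zeta_2$ and $t_i=t(\zeta_i)$. For $F_1,F_2\in L^1\cap L^2$, $F_3\in L^2$ and a measurable set $E\subset\mathbb R^4$, define the absolutely convergent integral
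$$\mathcal T_E=(2\pi)^{-1/2}\iint_Ee^{i\sigma(\zeta_1,\zeta_2)}\operatorname{tr}\big[F_1(\zeta_1)F_2(\zeta_2)F_3(\zeta_3)\big]\,d\zeta_1\,d\zeta_2 .$$
When $E=\mathbb R^4$, this pairs $F_3$ with $\operatorname{Op}^{-1}(\operatorname{Op}(F_1)\operatorname{Op}(F_2))$. The Hilbert–Schmidt norm is submultiplicative, so $|\mathcal T_{\mathbb R^4}|\le\prod\|F_i\|_2$. Applying this to $1_{E_i}F_i$ gives
$$|\mathcal T_E|\le\prod_{i=1}^3\|1_{E_i}F_i\|_2\qquad\text{if }E=\{\zeta_i\in E_i,\ i=1,2,3\}. \tag{3.1}$$
By duality, the bound for $W_2$ follows if we show $|\mathcal T_{\{t_1>t_2\}}|\lesssim1$ whenever all $\|F_i\|_2=1$.

The relation $\zeta_1+\zeta_2+\zeta_3=0$ says that
$$k_1+k_2+k_3=0,\qquad k_1t_1+k_2t_2+k_3t_3=0 .$$
Split the integral according to the six possible sign patterns of $(k_1,k_2,k_3)$. This amounts to restricting each $F_i$ to a half-plane. In each pattern two frequencies $k_a,k_b$ have the same sign, and the remaining index $c$ satisfies
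$$t_c=\frac{k_at_a+k_bt_b}{k_a+k_b}.$$
So **$t_c$ is a strict convex combination of $t_a$ and $t_b$.** The order of $t_a$ and $t_b$ therefore determines the order of all three times. After exchanging the names $a,b$ if necessary, the condition $t_1>t_2$ is equivalent to $t_a>t_b$.

We now use a dyadic decomposition by mass, as in Christ and Kiselev [3]. Let $\gamma$ be the Gaussian distribution function, and put
$$\mu(\tau)=\tfrac14\Big(\gamma(\tau)+\sum_{i=1}^3\|1_{\{t(\zeta)\le\tau\}}F_i\|_2^2\Big).$$
This is an increasing homeomorphism from $\mathbb R$ to $(0,1)$. Let $J$ run over the preimages of the half-open dyadic subintervals of $[0,1)$, and let $J^-,J^+$ be the left and right children of $J$.

The set $\{t_a>t_b\}$ is the disjoint union of the sets $\{t_a\in J^+,\ t_b\in J^-\}$. On each of these, $t_c\in J$ automatically. By (3.1), an interval of generation $m$ contributes at most $(4\cdot2^{-m})^{3/2}$. Hence
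$$|\mathcal T_{\{t_1>t_2\}}|\le6\sum_{m\ge0}2^m(4\cdot2^{-m})^{3/2}<\infty .$$

**Higher orders.** We use the extension argument of Lyons [13]; compare [6]. Bisect $I$ repeatedly so that each interval $J$ of generation $m$ has $\|V\|^2_{\mathcal V(J)}=2^{-m}\|V\|^2_{\mathcal V(I)}$. Iterate the identity
$$W_n(J)=W_n(J^+)+W_n(J^-)+\sum_{i=1}^{n-1}W_i(J^+)W_{n-i}(J^-).$$
The sum of $W_n(J)$ over generation $m$ has operator norm at most $\sum_J(\int_J\|W\|\,dt)^n$. For $n\geq2$ this tends to zero, because the finite measure $\|W(t)\|\,dt$ is absolutely continuous with respect to $\|V(t)\|^2_{\dot H^{-1/2}}\,dt$. Thus
$$W_n(I)=\sum_J\sum_{i=1}^{n-1}W_i(J^+)W_{n-i}(J^-).$$
Let $c_n$ be the best constant in $\|W_n\|_{\mathfrak S}\le c_n\|V\|_{\mathcal V}^n$. For $n\ge3$ we obtain
$$c_n\le\sum_{m\ge0}2^m2^{-n(m+1)/2}\sum_{i=1}^{n-1}c_ic_{n-i}\le2\sum_{i=1}^{n-1}c_ic_{n-i}.$$
Choose $A$ with $c_1\le A$ and $c_2\le2A^2$. Comparison with the Catalan recursion gives $c_n\le(8A)^n$. ∎

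Let $U_V(t,s)$ be the propagator obtained by adding the potential $V$. For $s\le t$,
$$U(-t)U_V(t,s)U(s)=1+\sum_{n\ge1}(-i)^nW_n([s,t]).$$
If $\|V\|_{\mathcal V}\le L$, split $[s,t]$ into $O(1+L^2)$ intervals on which $V$ is small. This gives
$$\|U(-t)U_V(t,s)U(s)-1\|_{\mathfrak S}\le C_L\|V\|_{\mathcal V([s,t])}. \tag{3.2}$$

## 4. Linear and bilinear estimates

Now take $\mathfrak h=L^2(\mathbb R_y;\mathbb C^d)$, $U(t)=e^{it\Delta}$ and $I=[0,T]$. Constants are independent of $d$ and $T$. Let
$$S=L^4_{t,x,y}\cap L^6_{t,x}L^2_y,\qquad S'=L^1_tL^2+L^{4/3}_{t,x,y}+L^{6/5}_{t,x}L^2_y .$$
In the $S'$ norm we allow only decompositions whose three terms also belong to $L^1_tL^2$. The Strichartz estimates in dimensions two and one, with Minkowski's inequality, give $\|U(t)f\|_S\lesssim\|f\|_2$.

For admissible $Z$, Parseval's identity gives
$$\Big|\int_I\langle v,Zu\rangle\,dt\Big|=\Big|\iint\operatorname{tr}\big[Z\,(u\otimes\bar v)\big]\,dx\,dt\Big|\le\|Z\|_{\mathcal V}\|u\otimes\bar v\|_{\mathcal B}. \tag{4.1}$$
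The supremum of the left side over admissible $Z$ of norm one equals $\|u\otimes\bar v\|_{\mathcal B}$.

**Proposition 4.1.** *For $k=1,2$, let $u_k\in C(I;\mathcal H)$ solve $(i\partial_t+\Delta)u_k=V_ku_k+F_k$, where $V_k$ is admissible and $\|V_k\|_{\mathcal V}\le L$. Put $a_k=\|u_k(0)\|_2+\|F_k\|_{S'}$. Then*
$$\|u_k\|_{L^\infty L^2\cap S}\le C_La_k,\qquad \|u_1\otimes\bar u_2\|_{\mathcal B}\le C_La_1a_2 .$$

*Proof.* We use the step-function decomposition from the theory of $U^p$ and $V^p$ spaces (see [5]). Suppose that $\|g(t)-g(s)\|\le\nu([s,t])^{1/\rho}$ for a finite atomless measure $\nu$. Bisect $I$ repeatedly according to $\nu$, freeze $g$ at left endpoints, and take differences of successive generations. We obtain a uniformly convergent expansion
$$g=g(0)+\sum_{n\ge1}g_n, \tag{4.2}$$
where $g_n$ is a step function with $2^n$ steps, each of norm at most $(2^{-n}\nu(I))^{1/\rho}$.

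*Strichartz estimate when $F_k=0$.* The $L^\infty L^2$ bound follows from (3.2). Also by (3.2), the expansion (4.2) applies to $g=U(-t)u_k$ with $\rho=2$. Both time exponents in $S$ are at least $4$, so $\|U(t)g_n\|_S\le C_L2^{n/4-n/2}a_k$. This is summable.

*Bilinear estimate when $F_k=0$.* Let $Z$ be admissible with $\|Z\|_{\mathcal V}=1$. Solve
$$(i\partial_t+\Delta)w=V_2^*w+Zu_1,\qquad w(0)=0 .$$
The pair $(w,u_1)$ solves a system with potential $\begin{pmatrix}V_2^*&Z\\0&V_1\end{pmatrix}$, whose norm is at most $2L+1$. Hence $\|w(T)\|_2\le C_La_1$. Since $\frac d{dt}\langle u_2,w\rangle=-i\langle u_2,Zu_1\rangle$, we get
$$\Big|\int_I\langle u_2,Zu_1\rangle\,dt\Big|\le C_La_1a_2 .$$
Now take the supremum over $Z$.

*Forcing.* By linearity, we may assume that each $F_k$ is measured in a single summand of $S'$. Its time exponent satisfies $\rho\le\frac43$. Write $u_k=U_{V_k}(t,0)g(t)$. Since $U_V(t,0)^{-1}=U_{V^*}(t,0)^*$,
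$$g(t)=u_k(0)-i\int_0^tU_{V_k^*}(s,0)^*F_k(s)\,ds .$$
By the dual of the homogeneous estimates, (4.2) applies to $g$ with this $\rho$. The $\ell^2$ norm of the steps of $g_n$ is at most $C_L2^{n/2-n/\rho}a_k$, which is summable.

For functions of the form $\sum_J1_J(t)U_{V_k}(t,0)f_J$ with disjoint intervals $J$, the homogeneous estimates give both claimed bounds with $a_k$ replaced by $(\sum_J\|f_J\|_2^2)^{1/2}$. In the bilinear case one sums squares over the intersections of the two partitions. Summing over generations and using Fatou's lemma completes the proof. ∎

The following notation packages these estimates. For a scalar function $u$, let $[u]_L$ be the infimum of $\|\mathbf u(0)\|_2+\|\mathbf F\|_{S'}$ over all $d$ and all $\mathbb C^d$-valued solutions of
$$(i\partial_t+\Delta)\mathbf u=\mathbf V\mathbf u+\mathbf F,\qquad \mathbf V\text{ admissible},\quad\|\mathbf V\|_{\mathcal V}\le L,$$
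whose first component is $u$. This quantity is nonincreasing in $L$.

Multiplying a kernel by $\operatorname{sgn}(y-y')$ preserves its Hilbert–Schmidt norm. So Proposition 4.1 gives
$$\|u\|_{L^\infty L^2\cap S}\le C_L[u]_L,\qquad \|\mathcal Q(u,v)\|_{\mathcal V}=\tfrac12\|u\otimes\bar v\|_{\mathcal B}\le C_L[u]_L[v]_L. \tag{4.3}$$

Next suppose that $(i\partial_t+\Delta)w=Vw+Z_1u_1+Z_2u_2+F$, with admissible potentials and $\|V\|_{\mathcal V}\le1$. Then
$$[w]_{2L+3}\le\|w(0)\|_2+\|F\|_{S'}+\sum_{k=1,2}\|Z_k\|_{\mathcal V}[u_k]_L. \tag{4.4}$$
To see this, consider the vector $(w,\|Z_1\|_{\mathcal V}\mathbf u_1,\|Z_2\|_{\mathcal V}\mathbf u_2)$. It solves a triangular system with diagonal blocks $V,\mathbf V_1,\mathbf V_2$ and two off-diagonal blocks of norm at most one.

Finally, if $\|u\|_S,\|v\|_S\le1$, Hölder's inequality gives
$$\|\mathcal N(u)-\mathcal N(v)\|_{S'}\lesssim(\|u\|_S+\|v\|_S)^2\|u-v\|_S. \tag{4.5}$$

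## 5. Nonlinear estimates

Call a potential *smooth* if it is a finite sum of terms $\mathcal Q(u,v)$ with $u,v\in C(I;H^\infty)$. Smooth potentials are admissible, and by (2.1) they map $H^\infty$ to itself. In this section $\|Z\|$ means $\|Z\|_{\mathcal V(I)}$.

Fix $R$, and let
$$\mathcal F_R=\{\mathcal G\psi:\ \|\psi\|_2\le R,\ P_{>1}\psi=0\}.$$
This is a bounded subset of $H^\infty$. We regard $f\in\mathcal F_R$ as constant in time. For $T\le1$ we have $[f]_0\le\|f\|_2+\|\Delta f\|_2\lesssim_R1$.

For a smooth potential $Z$, define $w_Z$ and $\mathcal RZ$ by
$$(i\partial_t+\Delta)w_Z=Zf,\quad w_Z(0)=0,\qquad \mathcal RZ=\mathcal Q(w_Z,f)+\mathcal Q(f,w_Z).$$

**Lemma 5.1.** *There is $T_0(R)>0$ such that $\|Z\|\lesssim_R\|Z-\mathcal RZ\|$ for all $T\le T_0$, all $f\in\mathcal F_R$ and all smooth $Z$.*

*Proof.* All constants may depend on $R$, and $T\le1$. Put $w=w_Z$ and $G=Z-\mathcal RZ$. By (4.3) and (4.4),
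$$\|w\|_{L^\infty L^2}\lesssim\|Z\|. \tag{5.1}$$
Substitute $Z=\mathcal RZ+G$ in the equation for $w$ and use (2.1). This gives
$$w_t=i\Delta w-\alpha w_x-\beta\bar w_x+E-iGf, \tag{5.2}$$
where $\alpha=\partial_y^{-1}|f|^2$ is real, $\beta$ is the operator $g\mapsto f\partial_y^{-1}(fg)$, and $\|E\|_2\lesssim\|w\|_2$. Here and below we use the bound
$$\|f_1\partial_y^{-1}(f_2g)\|_2\le\tfrac12\|f_1\|_{L^\infty_xL^2_y}\|f_2\|_{L^\infty_xL^2_y}\|g\|_2. \tag{5.3}$$

*Step 1: the multiplier.* Set
$$m=\|f\|_{L^2_y}^2,\qquad \varphi(x)=\int_{-\infty}^xm,\qquad h=p\langle p\rangle^{-1},\qquad\Lambda=\langle p\rangle^{1/2},$$
$$P=R^2-\tfrac12(\varphi h+h\varphi),\qquad A^2=\int_I\langle\Lambda w,m\Lambda w\rangle\,dt .$$
Since $0\le\varphi\le R^2$, we have $P\ge0$.

The functions $\varphi$, $\alpha(\cdot,y)$ and $x\mapsto f(x,\cdot)\in L^2_y$ are bounded together with all their derivatives, uniformly in $y$ and $f$. Pseudodifferential calculus in $x$ therefore shows that the operators
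$$i[p^2,P]+2\Lambda m\Lambda\qquad\text{and}\qquad[P,\alpha\partial_x]$$
are bounded on $L^2$. It also shows that
$$\Lambda(w\otimes\bar f)-(\Lambda w)\otimes\bar f\qquad\text{and}\qquad\Lambda\big((Pw)\otimes\bar f\big)-P\big((\Lambda w)\otimes\bar f\big)$$
are $O(\|w\|_2)$ in $L^2_x\mathfrak S$. The $L^2_{t,x}\mathfrak S$ norm of $(\Lambda w)\otimes\bar f$ is $A$. So (5.1) gives
$$\|w\otimes\bar f\|_{\mathcal B}+\|(Pw)\otimes\bar f\|_{\mathcal B}\lesssim A+T^{1/2}\|Z\|. \tag{5.4}$$

Now integrate $\frac d{dt}\langle w,Pw\rangle$ using (5.2). The Laplacian contributes $\langle w,i[p^2,P]w\rangle$. The transport term is bounded because
$$2\operatorname{Re}\langle Pw,\alpha w_x\rangle=\langle w,([P,\alpha\partial_x]-\alpha_xP)w\rangle=O(\|w\|_2^2).$$
The term containing $G$ is estimated by (4.1) and (5.4). Since $w(0)=0$ and $P\ge0$, we obtain
$$A^2\lesssim T\|Z\|^2+\|G\|\big(A+T^{1/2}\|Z\|\big)+\Big|\int_I\langle w,P\beta\bar w_x\rangle\,dt\Big|. \tag{5.5}$$

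*Step 2: the conjugate term.* The last term in (5.5) is nonresonant, so we integrate by parts in time. Put $\lambda=T^{-1/2}\geq1$ and
$$K=P\beta\,\partial_x(\lambda^2-\Delta)^{-1}.$$
By (5.3), $P\beta$ and its iterated commutators with $\partial_x$ and $\partial_y$ are bounded on $L^2$. It follows that $\|K\|_{L^2\to L^2}\lesssim\lambda^{-1}$. It also follows that
$$K:H^{-1}\to L^2,\qquad K:L^2\to H^1,\qquad[\Delta,K]:L^2\to L^2$$
are bounded uniformly in $\lambda$. Moreover,
$$\Delta K+K\Delta=-2P\beta\partial_x+2\lambda^2K+[\Delta,K].$$
Using the equation in the form $w_t=i\Delta w-iZf$, we find
$$\frac d{dt}\langle w,K\bar w\rangle=2i\langle w,P\beta\bar w_x\rangle+O\big(\lambda\|w\|_2^2+\|w\|_2\|Zf\|_{H^{-1}}\big).$$
Since $\|f\otimes\bar g\|_{H^1_x\mathfrak S}\lesssim\|g\|_{H^1}$, duality gives $\|Zf\|_{L^2_tH^{-1}}\lesssim\|Z\|$. Therefore
$$\Big|\int_I\langle w,P\beta\bar w_x\rangle\,dt\Big|\lesssim(\lambda^{-1}+T\lambda+T^{1/2})\|Z\|^2\lesssim T^{1/2}\|Z\|^2 .$$

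*Step 3: conclusion.* Now (5.5) gives $A\lesssim\|G\|+T^{1/4}\|Z\|$. By (5.4),
$$\|Z\|\le\|G\|+\|w\otimes\bar f\|_{\mathcal B}\lesssim\|G\|+T^{1/4}\|Z\| .$$
For small $T$ the last term is absorbed. ∎

**Proposition 5.2.** *There are positive numbers $\varepsilon_0$, $\varepsilon_1(R)$ and $T_1(R)$ with the following property. Let $u,v$ be smooth solutions of (2.2) on $[0,T]$, and assume one of:*

1. *$\|u_0\|_2,\|v_0\|_2\le\varepsilon_0$, with $T$ arbitrary;*
2. *$\|u_0-f\|_2,\|v_0-f\|_2\le\varepsilon_1$ for some $f\in\mathcal F_R$, and $T\le T_1$.*

*Then $\|\mathcal Q(u,u)\|+\|u\|_S\le1$, and*
$$[u-v]_5+\|\mathcal Q(u,u)-\mathcal Q(v,v)\|\lesssim\|u_0-v_0\|_2 .$$
*The constant is independent of $T$. In case 2 it may depend on $R$.*

*Proof.* Put $V=\mathcal Q(u,u)$ and $\eta=\|V\|+\|u\|_S$. Computed on $[0,T']$, the quantity $\eta$ is continuous in $T'$ and vanishes at $T'=0$. We first estimate it under the bootstrap assumption $\eta\le1$. Then (4.5) gives
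$$[u]_1\le\|u_0\|_2+C\eta^3. \tag{5.6}$$

*Size in case 1.* By (4.3) and (5.6), $\eta\lesssim\varepsilon_0+\eta^3$. By continuity, $\eta+[u]_1\lesssim\varepsilon_0$ on all of $[0,T]$.

*Size in case 2.* Given $\varepsilon_1\le1$, choose $T_1\le T_0$ so that, for all $f\in\mathcal F_R$,
$$\|\mathcal Q(f,f)\|+\|f\|_S+\|\Delta f\|_{L^1L^2}\le\varepsilon_1 .$$
Put $z=u-f$ and $z_1=z-w_V$. Both have initial value $u_0-f$, and
$$
\begin{aligned}
(i\partial_t+\Delta)z&=Vz+Vf+\mathcal N(u)-\Delta f,\\
(i\partial_t+\Delta)z_1&=Vz+\mathcal N(u)-\Delta f .
\end{aligned}
$$
By (4.4),
$$[z]_3\lesssim\varepsilon_1+\|V\|+\eta^3,\qquad[z_1]_9\lesssim\varepsilon_1+\eta^2 .$$
Expanding $V=\mathcal Q(f+z,f+z)$ gives
$$V-\mathcal RV=\mathcal Q(f,f)+\mathcal Q(z_1,f)+\mathcal Q(f,z_1)+\mathcal Q(z,z).$$
So Lemma 5.1 and (4.3) yield $\|V\|\lesssim\varepsilon_1+\eta^2$. Also $\|u\|_S\lesssim\varepsilon_1+[z]_3$, and hence $\eta\lesssim\varepsilon_1+\eta^2$. For small $\varepsilon_1$, continuity gives
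$$\eta+[u-f]_3\lesssim\varepsilon_1,\qquad[u]_1\lesssim1$$
on all of $[0,T]$. In both cases $v$ obeys the same bounds as $u$.

*Differences.* Put $w=u-v$ and
$$Z=\mathcal Q(u,u)-\mathcal Q(v,v)=\mathcal Q(w,u)+\mathcal Q(v,w).$$
Then
$$(i\partial_t+\Delta)w=\mathcal Q(v,v)w+Zu+\mathcal N(u)-\mathcal N(v).$$
By (4.4), $[w]_5$ is finite. The contribution of $\mathcal N(u)-\mathcal N(v)$ is absorbed using (4.5) and (4.3), leaving
$$[w]_5\lesssim\|w(0)\|_2+\|Z\|. \tag{5.7}$$
In case 1, (4.3) gives $\|Z\|\lesssim\varepsilon_0[w]_5$, and the claim follows.

In case 2, put $w_1=w-w_Z$. It satisfies
$$(i\partial_t+\Delta)w_1=\mathcal Q(v,v)w+Z(u-f)+\mathcal N(u)-\mathcal N(v).$$
By (4.4) and (5.7), $[w_1]_{13}\lesssim\|w(0)\|_2+\varepsilon_1\|Z\|$. Furthermore,
$$Z-\mathcal RZ=\mathcal Q(w_1,f)+\mathcal Q(f,w_1)+\mathcal Q(w,u-f)+\mathcal Q(v-f,w).$$
Lemma 5.1, (4.3) and (5.7) now give $\|Z\|\lesssim\|w(0)\|_2+\varepsilon_1\|Z\|$. All implicit constants depend only on $R$ and $\kappa$, so we can choose $\varepsilon_1$ to absorb the last term. ∎

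## 6. Proof of Theorem 1

The symmetry $\phi\mapsto\bar\phi(-t,x,-y)$ reduces the proof to positive times. In (a), scaling reduces it to $N=1$.

**The Lipschitz bound for smooth solutions.** We first prove (1.3) on any compact interval $[0,T']\subset I$ on which both smooth solutions exist. In case (b) it follows from Proposition 5.2, (4.3) and the Lipschitz bounds for $\mathcal G^{\pm1}$.

In case (a), let $\ell$ be the Lipschitz constant of $\mathcal G$ on the $L^2$ ball of radius $R$. Take $T=T_1$, $\varepsilon=\varepsilon_1/(2\ell)$ and $f=\mathcal G(\phi_0-P_{>1}\phi_0)$. Proposition 5.2 gives $\|\phi\|_Y\lesssim1$ for every smooth datum in $\mathcal U$. It also gives (1.3) when $\|\phi_0-\psi_0\|_2\le\varepsilon$, since both gauged data are then within $\varepsilon_1$ of $f$. When $\|\phi_0-\psi_0\|_2>\varepsilon$, (1.3) follows from the uniform bound.

**Existence.** The equation and the set $\mathcal U$ are translation invariant. Write $\delta_hg=g(\cdot+h)-g$ for $h\in\mathbb R^2$. Applying (1.3) to a solution and its translate gives
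$$\sup_t\|\delta_h\phi(t)\|_2\le C\|\delta_h\phi_0\|_2. \tag{6.1}$$
Letting $h\to0$, we get $\|\nabla\phi(t)\|_2\le C\|\nabla\phi_0\|_2$. By Lim's continuation criterion, smooth solutions exist on all of $I$. Fourier truncation shows that $\mathcal U\cap H^\infty$ is dense in $\mathcal U$. So the solution map extends uniquely, and (1.3) and (6.1) persist.

**Regularity.** For $0<s<1$,
$$\|g\|_{\dot H^s}^2=c_s\int\|\delta_hg\|_2^2\,|h|^{-2-2s}\,dh .$$
Thus (6.1) gives the bounds in (c), with difference quotients used for $s=1$.

Suppose that $\phi_0^n\to\phi_0$ in $\mathcal U\cap H^s$. By (1.3), the function $|h|^{-2-2s}\sup_t\|\delta_h(\phi^n-\phi)\|_2^2$ tends to zero for each $h\ne0$. By (6.1), it is dominated by
$$2C^2|h|^{-2-2s}\big(\|\delta_h\phi^n_0\|_2^2+\|\delta_h\phi_0\|_2^2\big),$$
which converges in $L^1(dh)$. Hence $\phi^n\to\phi$ in $H^s$, uniformly in time. Taking $\phi_0^n$ smooth also shows that $\phi\in C_b(I;H^s)$.

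**Scattering.** Let $u=\mathcal G\phi$ be a small smooth solution. By (3.2) and Proposition 4.1,
$$\|U(-t)u(t)-U(-s)u(s)\|_2\lesssim\|\mathcal Q(u,u)\|_{\mathcal V([s,t])}+\|u\|_{S([s,t])}^3 .$$
Both norms are finite on $[0,\infty)$ by Proposition 5.2. So $U(-t)u(t)$ has a limit $u_+$ in $L^2$. Since (1.3) is uniform in time, the same holds for rough solutions.

Let $\mathcal F$ be the unitary Fourier transform on $\mathbb R^2$, and put $M_tg(X)=(2it)^{-1}e^{i|X|^2/4t}g(X/2t)$ for $X\in\mathbb R^2$. For every $g\in L^2$ we have $U(t)g-M_t\mathcal Fg\to0$ in $L^2$. Since $\theta$ is homogeneous of degree zero, $\mathcal G^{-1}$ commutes with $M_t$. Therefore
$$\phi(t)=M_t\,\mathcal G^{-1}(\mathcal Fu_+)+o(1)=U(t)\phi_++o(1),\qquad \mathcal F\phi_+=\mathcal G^{-1}(\mathcal Fu_+).$$
This proves Theorem 1. ∎

**Remark 6.1.** A test function $g$ satisfies $[g]_0<\infty$. Let $u^n$ be smooth solutions approximating $u=\mathcal G\phi$. By Proposition 5.2 and (4.3), $\mathcal Q(u^n,u^n)\to\mathcal Q(u,u)$ in $\mathcal V$ and $u^n\otimes\bar g\to u\otimes\bar g$ in $\mathcal B$. Thus $u$ solves (2.2) in distributions, with $\mathcal Q(u,u)u$ defined by the pairing in (4.1).

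## 7. Proof of Theorem 2

We use the classical Lax pair and scattering operator of KP-I; see [18] for the theory with small localized data. The new input is the Hilbert–Schmidt bound of Proposition 3.1.

**The scattering map.** Apply §3 with $\mathfrak h=\mathbb C$, $U_\perp=1$, and $y$ in the role of time. Then $\mathcal V(\mathbb R)$ is the complex space $\dot H^{-1/2,0}$.

Each $W_n(q):=W_n(\mathbb R)$ is a homogeneous polynomial in the potential $q$. By Proposition 3.1 and polarization, it extends continuously from admissible potentials to all of $\mathcal V$. Hence
$$\Omega(q)=1+\sum_{n\ge1}(-i)^nW_n(q)$$
is a holomorphic map from a ball in $\mathcal V$ to $1+\mathfrak S(L^2(\mathbb R))$.

The first step of the proof of Proposition 3.1 shows that $W_1:\mathcal V\to\mathfrak S$ is an isomorphism. Put $\Psi=iW_1^{-1}(\Omega-1)$. Then $\Psi(0)=0$ and $\Psi'(0)=\mathrm{Id}$. Choose $\delta$ so that $\|\Psi'-\mathrm{Id}\|\le\frac12$ on the open ball of radius $4\delta$. On this ball $\Psi$ is biholomorphic onto its image, and
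$$\tfrac12\|q-\tilde q\|_{\mathcal V}\le\|\Psi(q)-\Psi(\tilde q)\|_{\mathcal V}\le\tfrac32\|q-\tilde q\|_{\mathcal V}. \tag{7.1}$$

**Its evolution.** Let $q\in C(\mathbb R;E^\infty)$ solve (1.4), with $\|q_0\|_{\mathcal V}<\delta$. Since $q,q_y\in C_tL^2_yH^1_x$, we have $q^2\in C_tL^2_yH^1_x$. Duhamel's formula then gives $q\in C(\mathbb R;\mathcal V)$. We claim that, as long as $\|q(t)\|_{\mathcal V}<4\delta$,
$$\Omega(q(t))=e^{-4t\partial_x^3}\,\Omega(q_0)\,e^{4t\partial_x^3}. \tag{7.2}$$

Put $\omega=-3\partial_x^{-1}q_y$. Let a superscript $\epsilon$ denote convolution in $y$ with a smooth nonnegative mollifier. Define
$$\mathsf A=i(\partial_x^2-q^\epsilon),\qquad\mathsf B=-4\partial_x^3+6q^\epsilon\partial_x+3q_x^\epsilon+i\omega^\epsilon .$$
A direct computation from (1.4) gives
$$\mathsf A_t-\mathsf B_y+[\mathsf A,\mathsf B]=-ie_\epsilon,\qquad e_\epsilon=3\partial_x\big((q^2)^\epsilon-(q^\epsilon)^2\big).$$
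As $\epsilon\to0$, we have $e_\epsilon(t)\to0$ in $L^1_yL^\infty_x$, boundedly on compact time intervals.

Let $\Sigma$ be the unitary propagator of $\partial_y\psi=\mathsf A\psi$ from $y=-b$ to $y=b$. It preserves $H^\infty(\mathbb R)$. Differentiate it in $t$ by Duhamel's formula and insert the identity above. On $H^\infty(\mathbb R)$ this gives
$$\partial_t\Sigma=\mathsf B|_{y=b}\,\Sigma-\Sigma\,\mathsf B|_{y=-b}+O_{L^2\to L^2}\big(\|e_\epsilon\|_{L^1_yL^\infty_x}\big).$$
Also $U(-b)\Sigma U(-b)=\Omega(1_{|y|<b}\,q^\epsilon)$. So for $f,g\in H^\infty(\mathbb R)$,
$$
\begin{aligned}
&\Big|\frac d{dt}\big\langle e^{-4t\partial_x^3}g,\ \Omega(1_{|y|<b}\,q^\epsilon)\,e^{-4t\partial_x^3}f\big\rangle\Big|\\
&\qquad\lesssim_{f,g}\ \sum_{y=\pm b}\big(\|q^\epsilon\|_{H^2_x}+\|\omega^\epsilon\|_{H^1_x}\big)+\|e_\epsilon\|_{L^1_yL^\infty_x}.
\end{aligned}
$$
Integrate in $t$, let $b\to\infty$, and then let $\epsilon\to0$. The integral of the right side tends to zero by dominated convergence. Continuity of $\Omega$ on the ball gives (7.2).

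**Conclusion.** In Fourier variables $(\xi,\xi')$, the kernel of $W_1(q)$ is $\mathcal Fq(k,\eta)$, where $k=\xi-\xi'$ and $\eta=\xi'^2-\xi^2$. The conjugation in (7.2) multiplies this kernel by
$$e^{4it(\xi^3-\xi'^3)}=e^{it(k^3+3\eta^2/k)},$$
which is the symbol of $e^{t\mathcal L}$. Thus (7.2) says that $\Psi(q(t))=e^{t\mathcal L}\Psi(q_0)$.

The group $e^{t\mathcal L}$ is unitary on $\mathcal V$. So (7.1) gives $\|q(t)\|_{\mathcal V}\le3\|q_0\|_{\mathcal V}<3\delta$, and by continuity the identity holds for all $t$. For two such solutions, (7.1) gives
$$\sup_t\|q(t)-\tilde q(t)\|_{\mathcal V}\le3\|q_0-\tilde q_0\|_{\mathcal V}.$$
Since $E^\infty\cap\mathcal V$ is dense in the real subspace of $\mathcal V$, Theorem 2 follows. ∎
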